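\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Lemma}[Theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Exam}[Theo]{Example}
\newtheorem{Remark}[Theo]{Remark}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\End}{{\rm End}}
\newcommand{\mmod}{{\rm mod}\,}
\newcommand{\add}{{\rm add}\,}
\newcommand{\ind}{{\rm ind}\,}
\newcommand{\str}{{\rm str}\,}
\newcommand{\op}{{\rm op}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Idempotent reduction for the Auslander--Smal\o\ conjecture}
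\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Auslander and Smal\o\ over an algebraically closed field: a functorially finite subcategory of $\mmod\Lambda$ which is closed under extensions has as many indecomposable Ext-projective modules as Ext-injective ones. The proof passes from an algebra of finite global dimension to an idempotent subalgebra. It rests on the fact, proved here, that the graded Cartan determinant of an algebra of finite global dimension is constant for every $\Z$-grading. We deduce that the Auslander--Reiten conjecture and Nunke's condition, which fail in general, hold when the relevant perpendicular category is contravariantly finite.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of any characteristic and $\Lambda$ is a basic finite dimensional $k$-algebra with $n(\Lambda)$ simple modules. We write $\mmod\Lambda$ for the category of finite dimensional left modules, $D$ for the $k$-dual, and $|M|$ for the number of non-isomorphic indecomposable summands of $M$. Subcategories are full and closed under finite sums and summands. For a module or subcategory $\cX$, we let ${}^\perp\cX$ consist of the modules $M$ with $\Ext^i_\Lambda(M,\cX)=0$ for all $i>0$, and define $\cX^\perp$ dually. A module $M$ is \emph{self-orthogonal} if $M\in{}^\perp M$.

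By a theorem of Auslander \cite{Aus}, every algebra is of the form $(1-e)\Gamma(1-e)$ with $\Gamma$ of finite global dimension. Bravo and Paquette \cite{BP} showed that finiteness of the finitistic dimension descends to $(1-e)\Gamma(1-e)$ when $e$ is primitive and its simple module has finite projective dimension. They observed that the same statement for arbitrary $e$ would prove the finitistic dimension conjecture. That conjecture has now been disproved \cite{O1}, and so have the Auslander--Reiten, Nakayama and Wakamatsu tilting conjectures \cite{O2,O3}. This raises two questions: which of the homological conjectures survive, and what information does descend from $\Gamma$ to its idempotent subalgebras? We show that a determinant descends, and use it to prove one of these conjectures.

Let $\cC$ be a subcategory of $\mmod\Lambda$ closed under extensions. A module $X\in\cC$ is \emph{Ext-projective} if $\Ext^1_\Lambda(X,\cC)=0$, and \emph{Ext-injective} if $\Ext_\Lambda^1(\cC,X)=0$. Auslander and Smal\o\ \cite{AS} proved in 1981 that $\cC$ has almost split sequences when it is functorially finite. They conjectured that the indecomposable modules of the two kinds are then equal in number; see \cite{En2} for the relation with the other homological conjectures. This is known when $\cC$ has finitely many indecomposables, when it is a torsion class, and when it is the perpendicular category of a tilting or cotilting module \cite{AS,AR}. In these cases one can count with the relative Auslander--Reiten translation or with tilting theory. Our main result is the general case.

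\begin{Theo}\label{A}
Let $\cC$ be a functorially finite subcategory of $\mmod\Lambda$ closed under extensions. If $\cC$ has only finitely many indecomposable Ext-projective modules, or only finitely many indecomposable Ext-injective modules, then both numbers are finite and they are equal.
\end{Theo}

Functorial finiteness cannot be omitted; see Example \ref{sharp}. We do not obtain the statement for Artin algebras over other base rings, and we do not decide whether both numbers can be infinite.

By work of Wakamatsu \cite{Wa} and Wei \cite{Wei}, the theorem reduces to counting the simple modules of two algebras whose repetitive algebras are stably equivalent. Rouquier \cite[Proposition 3.8]{Ro} counted the simple modules of a graded self-injective algebra by the degree of its graded Cartan determinant. In our situation this requires non-singular Cartan matrices. We remove that restriction by passing to an algebra $\Gamma$ of finite global dimension, whose graded Cartan determinant is of the form $\pm q^N$. For a positive grading it is elementary that $N=0$; compare \cite{Wi}. The gradings we meet may have negative degrees, and most of the work goes into the following.

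\begin{Theo}\label{B}
Let $\Gamma$ be a basic finite dimensional $\Z$-graded algebra of finite global dimension. Then its graded Cartan determinant is constant.
\end{Theo}

We regard $N$ as the index of a banded matrix, as in Kitaev's notion of flow \cite[Appendix C]{Ki}, and compute it by evaluating one trace in two ways. The trace identity is related to the Lefschetz formulas of \cite{Lu,Po,BN}. A lift to the Witt vectors makes it an identity of integers in positive characteristic.

Our first application concerns self-orthogonal modules. Without contravariant finiteness, both of its conclusions are false \cite{O2,CT}.

\begin{Prop}\label{C}
Let $M$ be self-orthogonal with ${}^\perp M$ contravariantly finite. Then $|M|\le n(\Lambda)$, and if equality holds then $M$ is a Wakamatsu tilting module.
\end{Prop}

The second is the following; compare \cite{RZ,Li}, where the first assertion is proved under other finiteness conditions.

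\begin{Prop}\label{Dd}
Assume that ${}^\perp\Lambda$ is contravariantly finite. Then every module in ${}^\perp\Lambda$ is Gorenstein projective. In particular, Nunke's condition and the generalized Nakayama conjecture hold for $\Lambda$.
\end{Prop}

\section{Main result}

\subsection{Traces on bimodules}\label{s1}

In this subsection and the next, $\Gamma$ is as in Theorem \ref{B}. Choose a complete set of primitive orthogonal idempotents $e_1,\dots,e_n$ in $\Gamma_0$. The \emph{graded Cartan matrix} is
$$C(q)=\Big(\sum_{d\in\Z}\dim (e_i\Gamma_de_j)\,q^d\Big)_{i,j}.$$
Let $V=\{1,\dots,n\}\times\Z$, and call $|v|=x$ the \emph{position} of $v=(i,x)$. Let $E$ be the covering of $\Gamma$. This is the algebra with idempotents $e_v$, $v\in V$, given by
$$E=\bigoplus_{u,v\in V}e_uEe_v,\qquad e_{(i,x)}Ee_{(j,y)}=e_i\Gamma_{x-y}e_j.$$
Put $S=\bigoplus_v ke_v$. Every bimodule $X$ is assumed to be the sum of the spaces $e_uXe_v$. We write $XY$ for $X\otimes_EY$ and $X^m$ for tensor powers over $E$. Tensor products of spaces are over $S$. Complexes are graded homologically, the Koszul sign rule is in force, $\simeq$ denotes homotopy of maps, and $\chi$ is the Euler characteristic.

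A \emph{cell complex} is a bounded complex of $E$-bimodules whose underlying graded bimodule is $E\otimes U\otimes E$, where the spaces $e_uUe_v$ are finite dimensional and vanish when $\big||u|-|v|\big|$ exceeds some bound. Its \emph{class} is the $V\times V$ matrix with entries $\chi(e_uUe_v)$. Products of cell complexes are cell complexes. They consist of projective bimodules, so morphisms from them in the derived category are homotopy classes of chain maps.

The minimal graded bimodule resolution of $\Gamma$ is finite. It lifts to a resolution $\ep:P\to E$ by a cell complex. Let $C$ be the matrix with entries $\dim e_uEe_v$. Since $e_vP$ resolves $e_vE$ and $Pe_v$ resolves $Ee_v$, the class of $P$ is a two-sided inverse $C^{-1}$ of $C$. Both matrices are invariant under translation. Hence $C(q)$ is invertible over $\Z[q,q^{-1}]$, and
$$\det C(q)=\pm q^N\quad\text{for some }N\in\Z.$$

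For a complex $X$ of bimodules, let $X_\natural=X/[E,X]$. The next lemma and its proof are due to Keller \cite{Ke1}.

\begin{Lemma}\label{HH}
The homology of $P_\natural$ is concentrated in degree zero, where it is $E_\natural=\bigoplus_vk[e_v]$.
\end{Lemma}

\begin{proof}
This homology is $HH_*(E)$. A complex of bimodules $X$ with all $e_vX$ perfect acts on $HH_*(E)$, and the action is additive on triangles \cite{Ke1,Ke2}. So the identity is the alternating sum of the actions of the terms of $P$. Each term has the form $(E\otimes U)\otimes E$, so its action factors through the map $HH_*(S)\to HH_*(E)$. This map is therefore surjective. It is split by the projection $E\to S$.
\end{proof}

We identify $E_\natural$ with the space $k^{(V)}$ of row vectors of finite support.

Let $G$ be a cell complex or $E$, let $X,X'$ be complexes of bimodules, and let $f:XG\to GX'$ be a chain map. For $x\in e_vXe_v$, the map $y\mapsto f(x\otimes y)$ goes from the finitely generated graded projective right module $e_vG$ to $e_vGX'$. Its Hattori--Stallings supertrace is an element of $X'_\natural$. This defines a chain map
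$$\Theta(f):X_\natural\to X'_\natural .$$
Linearity and cyclicity of the supertrace give the following rules.
\begin{enumerate}[(T1)]
\item If $f\simeq f'$ then $\Theta(f)\simeq\Theta(f')$. If $a$ and $b$ are chain maps with target $X$ and source $X'$, then $\Theta\big((1\otimes b)f(a\otimes1)\big)=b_\natural\,\Theta(f)\,a_\natural$.
\item For $t:G\to G'$ and $h:XG'\to GX'$ we have $\Theta\big(h(1\otimes t)\big)=\Theta\big((t\otimes1)h\big)$.
\item If $G=E$ then $\Theta(f)=f_\natural$.
\item If $X=X'=E$ and $G$ has class $g$, then $\Theta(1_G)$ is right multiplication by $Cg$ on $k^{(V)}$.
\end{enumerate}

Now let $F,G$ be cell complexes with $FG$ finite dimensional, let $f:FG\to GF$ be a chain map, and let $m\ge1$. Applying $f$ $m$ times gives $f_m:F^mG\to GF^m$. We consider two operators. The first is $\Theta=\Theta(f_m)$ on $(F^m)_\natural$. The second is
$$\Psi:\big((FG)^m\big)_\natural\xrightarrow{\ f^{\otimes m}\ }\big((GF)^m\big)_\natural\xrightarrow{\ \sim\ }\big((FG)^m\big)_\natural,$$
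where the last map moves the first factor $G$ to the end. For a chain map $\Phi$ of finite rank, let $\chi_1(\Phi)$ be the Euler characteristic of its generalized eigenspace for the eigenvalue $1$. It can be computed on the complex or on homology. The proof of Theorem \ref{B} depends on comparing these two operators.

\begin{Lemma}\label{torus}
The operators $\Theta$ and $\Psi$ have finite rank. Assume that they have no eigenvalues other than $0$ and $1$ on homology.
\begin{enumerate}[$(1)$]
\item If ${\rm char}\,k=0$ and $m=1$, then $\chi_1(\Theta)=\chi_1(\Psi)$.
\item If ${\rm char}\,k=p>0$ and $m=p^r$, then $\chi_1(\Theta)\equiv\chi_1(\Psi)\pmod{p^{r+1}}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $F=E\otimes U\otimes E$ and $G=E\otimes W\otimes E$, and choose homogeneous bases of $E,U,W$ compatible with the idempotents. The map $f$ is determined by a map of degree zero on the finite dimensional space $U\otimes E\otimes W$,
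$$\varphi(u\otimes c\otimes w)=\sum\alpha\otimes w'\otimes\beta\otimes u'\otimes\gamma\ \in\ E\otimes W\otimes E\otimes U\otimes E.$$
Below, indices lie in $\Z/m$, and in all words adjacent idempotents match.

The space $(F^m)_\natural$ has as a basis the cyclic words $u_1z_1\cdots u_mz_m$ with $u_i\in U$ and $z_i\in E$. To compute $\Theta$, we move a basis element $c_m\otimes w_m$ of the right module $G$ through such a word from right to left, and then take the trace. So $\Theta$ is obtained by applying $\varphi$ to $m$ triples $u_i\otimes c_i\otimes w_i$, contracting $c_i$ with $z_i\alpha_{i+1}$ and $w_i$ with $w'_{i+1}$, and making the substitution
\begin{equation}\label{row}
(u_i,z_i)\longmapsto(u'_i,\ \gamma_i\beta_{i+1}).
\end{equation}
Only finitely many basis words have non-zero image.

The finite dimensional space $((FG)^m)_\natural$ has as a basis the cyclic words $u_1c_1w_1z_1\cdots u_mc_mw_mz_m$. The operator $\Psi$ applies $\varphi$ to each $u_i\otimes c_i\otimes w_i$ and makes the substitution
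\begin{equation}\label{diag}
(u_i,c_i,w_i,z_i)\longmapsto\big(u'_i,\ (\gamma_iz_i)\alpha_{i+1},\ w'_{i+1},\ \beta_{i+1}\big).
\end{equation}

Now place a copy of $\varphi$ at each point $(i,j)$ of $(\Z/m)^2$, and join inputs to outputs by the rules
$$u_{i,j}=u'_{i,j-1},\qquad w_{i,j}=w'_{i+1,j},\qquad c_{i,j}=(\gamma_{i,j-1}\,\beta_{i+1,j-1})\,\alpha_{i+1,j}.$$
Each output is used exactly once, so the total contraction is a scalar, given by a finite sum. We compute it in two ways.

First group the points into the $m$ rows on which $j$ is constant, and put $z_i=\gamma_{i,j-1}\beta_{i+1,j-1}$ in row $j$. Each row is the operator \eqref{row}, so the scalar is the supertrace $\str\Theta^m$. Next group the points into the $m$ diagonals on which $j-i$ is constant, and put $z_i=\beta_{i+1,j}$ at the point $(i,j)$. Each diagonal is the operator \eqref{diag}, so the scalar is $\str\Psi^m$. A contraction of even tensors, with Koszul signs, does not depend on the order in which it is carried out. Therefore
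\begin{equation}\label{fub}
\str\Theta^m=\str\Psi^m.
\end{equation}
This proves (1).

The triple product was bracketed in the same way in both computations. Hence, if $\Theta$ and $\Psi$ are defined by \eqref{row} and \eqref{diag}, then \eqref{fub} is a polynomial identity in the structure constants of $\varphi$ and of the multiplication. It uses neither associativity nor the differentials. For (2), lift these constants to the ring $\mathcal O$ of Witt vectors of $k$, lifting $0$ to $0$. We obtain degree-preserving lifts $\tilde\Theta,\tilde\Psi$ with $\str\tilde\Theta^m=\str\tilde\Psi^m$.

We recall a classical congruence. For square matrices $B,B'$ over $\mathcal O$,
$${\rm tr}\,(B+pB')^{p^r}\equiv{\rm tr}\,B^{p^r}\pmod{p^{r+1}}.$$
Indeed, expand the left side and group the words into rotation classes. A class of size $p^s$ involving $B'$ has at least $p^{r-s}$ letters $B'$, and $s+p^{r-s}\ge r+1$. Comparing with a triangular lift, we see that ${\rm tr}\,B^{p^r}$ is congruent to $\sum[\lambda]^{p^r}$. Here $\lambda$ runs through the eigenvalues of $B$ modulo $p$, and $[\lambda]$ is the Teichm\"uller lift. In a supertrace, the non-zero eigenvalues that do not occur on homology cancel. So $\str\tilde\Theta^m\equiv\chi_1(\Theta)$ and $\str\tilde\Psi^m\equiv\chi_1(\Psi)$ modulo $p^{r+1}$.
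\end{proof}

\subsection{The graded Cartan determinant}\label{s2}

We apply Lemma \ref{torus} to two truncations of $P=E\otimes U\otimes E$. Call the basis elements of $e_uUe_v$ \emph{cells} of position $|u|$. Choose $\rho$ such that the differential changes the position of a cell by at most $\rho$. Let $\Pi$ be the diagonal matrix with entry $1$ at $v$ if $|v|\le0$, and entry $0$ otherwise.

For $L>0$, the cells of degree $h$ and position at least $-L+h\rho$, for all $h$, span a subcomplex $F$ of $P$. The cells of degree $h$ and position at most $-h\rho$ also span a subcomplex, whose class differs from $C^{-1}\Pi$ in finitely many entries. Add to the latter finitely many cells of degrees $0$ and $1$, with zero differential, so as to obtain a cell complex $G$ of class exactly $C^{-1}\Pi$. Map the new cells to zero in $P$. We write $\ep$ for the resulting maps from $F$, $G$ and their products to $E$.

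There is a constant $c$, independent of $L$, with the following properties, and with the same properties for multiplication by $e_v$ on the right.
\begin{itemize}
\item For $X=E,P,F,G$, we have $e_uXe_v=0$ if $\big||u|-|v|\big|>c$.
\item $e_vF=e_vP$ if $|v|>-L+c$, and $e_vF=0$ if $|v|<-L-c$.
\item $e_vG=e_vP$ if $|v|<-c$, and $e_vG=0$ if $|v|>c$.
\end{itemize}
In particular $FG$ and $GF$ are finite dimensional. Fix $m=1$ in characteristic zero and $m=p^r$ in characteristic $p$, and take $L>3(2m+1)c$. Cell complexes are projective on each side, so we get:

\medskip
\noindent$(*)$ \emph{Let $Z$ be a product of at most $2m$ factors $F$ and $G$. Removing a factor $F$ by means of $\ep$ is a quasi-isomorphism on $e_vZ$ when $|v|\ge-2L/3$. Removing a factor $G$ is a quasi-isomorphism on $e_vZ$ when $|v|\le-L/3$.}
\medskip

Let $1\le s\le m$, and let $Z$ be $(FG)^s$ or $(GF)^s$. Removing factors gives a commutative square with corners $Z,F^s,G^s,E$. By $(*)$, after multiplying by any $e_v$, two of its parallel sides are quasi-isomorphisms. So there is a triangle
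\begin{equation}\label{MV}
Z\longrightarrow F^s\oplus G^s\longrightarrow E\longrightarrow Z[1]
\end{equation}
in the derived category of bimodules. Comparing the two triangles for $s=1$, we obtain a homotopy equivalence $f:FG\to GF$ such that
\begin{equation}\label{comp}
(\ep\otimes1)f\simeq1\otimes\ep:FG\to F,\qquad(1\otimes\ep)f\simeq\ep\otimes1:FG\to G.
\end{equation}
Let $\Theta$ and $\Psi$ be the operators attached to $f$ and $m$.

\begin{Lemma}\label{Psi}
The operator $\Psi^m$ is the identity on homology. Hence $\Psi$ has $1$ as its only eigenvalue on homology, and $\chi_1(\Psi)=\chi\big(((FG)^m)_\natural\big)$.
\end{Lemma}

\begin{proof}
Take $Z=(FG)^m$ in \eqref{MV}, replace $E$ by $P$, and apply $(-)_\natural$. By $(*)$, each $[e_v]$ is the image of a cycle in $e_vF^me_v$ or in $e_vG^me_v$. By Lemma \ref{HH}, the connecting map is therefore zero, and
$$H_*(Z_\natural)\longrightarrow H_*\big((F^m)_\natural\big)\oplus H_*\big((G^m)_\natural\big)$$
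is injective. By \eqref{comp}, this map intertwines $\Psi$ with the identity on the first summand and with the cyclic rotation on the second. The $m$-th power of the rotation is the identity. The last assertion follows since $m$ is $1$ or a power of the characteristic.
\end{proof}

Put $X=F^m$. Let $H_0$ and $R$ be the kernel and the image of $\ep_*:H_*(X_\natural)\to k^{(V)}$. By $(*)$, the space $R$ contains all $[e_v]$ with $|v|\ge-2L/3$. It is contained in the span of those with $|v|\ge-L-c$.

\begin{Lemma}\label{Theta}
The operator $\Theta$ induces the identity on $H_0$ and right multiplication by $\Pi$ on $R$. Hence its eigenvalues on homology are $0$ or $1$, the space $H_0$ is finite dimensional, and
$$\chi_1(\Theta)=\chi(H_0)+\dim(R/\ker\Pi).$$
\end{Lemma}

\begin{proof}
By induction, the relations \eqref{comp} hold for $f_m:XG\to GX$ in place of $f$. The second relation and (T1) give $\ep_*\Theta=\Theta(1_G)\ep_*$. By (T4), $\Theta(1_G)$ is right multiplication by $CC^{-1}\Pi=\Pi$.

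Complete the map $X\to P$ to a triangle $K\xrightarrow{\iota}X\to P\to K[1]$ of cell complexes. By Lemma \ref{HH}, $H_0$ is the image of $H_*(K_\natural)$. Let $Y$ be the cone of $\ep\otimes1:GX\to X$. By $(*)$, the complex $e_vK$ is acyclic for $|v|\ge-2L/3$, and $e_uY$ is acyclic for $|u|\le-L/3$.

We claim that there are no non-zero morphisms from $K$ to any shift of $Y$ in the derived category. Indeed, $K$ is homotopy equivalent to $PK$. The latter has a finite filtration whose factors are sums of shifts of complexes $Ee_u\otimes_ke_vK$ with $\big||u|-|v|\big|\le c$. The complex of bimodule maps from such a summand to $Y$ is the complex of right module maps from $e_vK$ to $e_uY$. It is acyclic, since $e_vK$ is a bounded complex of projectives and one of $e_vK$, $e_uY$ is acyclic. This proves the claim. The same argument applies to $KG$.

So composition with $\ep\otimes1:GX\to X$ is bijective on homotopy classes of maps from $K$, and from $KG$. Choose $h:K\to GX$ with $(\ep\otimes1)h\simeq\iota$. The two maps $f_m(\iota\otimes1)$ and $h(1\otimes\ep)$ from $KG$ to $GX$ both become $\iota\otimes\ep$ after composition with $\ep\otimes1$. They are therefore homotopic. Using (T1)--(T3), we find
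$$\Theta\,\iota_\natural=\Theta\big(f_m(\iota\otimes1)\big)\simeq\Theta\big(h(1\otimes\ep)\big)=\Theta\big((\ep\otimes1)h\big)\simeq\iota_\natural .$$
Thus $\Theta$ is the identity on $H_0$. The remaining assertions hold because $\Theta$ has finite rank and $\Pi$ is an idempotent whose kernel lies in $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Below, $\equiv$ means equality in characteristic zero and congruence modulo $p^{r+1}$ in characteristic $p$. Lemmas \ref{torus}, \ref{Psi} and \ref{Theta} give
\begin{equation}\label{one}
\chi(H_0)+\dim(R/\ker\Pi)\equiv\chi\big(((FG)^m)_\natural\big).
\end{equation}

Now repeat the argument over $E^\op$, with the same complexes $F$ and $G$. The order of products is reversed, and we use a homotopy inverse of $f$. The spaces $H_0$ and $R$ do not change. Neither does the right side of \eqref{one}, since $((GF)^m)_\natural\cong((FG)^m)_\natural$. The only change is in (T4), where $C$ and the class of $G$ are transposed. So $\Pi$ is replaced by the idempotent
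$$\Pi'=C^t\,\Pi\,(C^{-1})^t.$$
Its kernel is $(\ker\Pi)(C^{-1})^t$. This lies in the span of the $[e_v]$ with $|v|>-c$, and hence in $R$. We obtain \eqref{one} with $\Pi'$ in place of $\Pi$, and so
$$\dim(R/\ker\Pi)\equiv\dim(R/\ker\Pi').$$

Identify $k^{(V)}$ with $k[q,q^{-1}]^n$, so that $\ker\Pi=q\,k[q]^n$. Then $\ker\Pi'$ is the image of this lattice under a matrix over $k[q,q^{-1}]$ of determinant $\pm q^{\pm N}$. By the theory of elementary divisors, the two dimensions above differ by $\pm N$. Hence $N\equiv0$. In characteristic $p$ this holds for every $r$, so $N=0$ in all cases.
\end{proof}

\subsection{Descent to the idempotent subalgebra}

Let $A=\Lambda\ltimes D\Lambda$ be the trivial extension, graded with $\Lambda$ in degree $0$ and $D\Lambda$ in degree $1$. Graded $A$-modules are the modules over the repetitive algebra of $\Lambda$. Let $\cT_\Lambda$ be the stable category of finite dimensional graded $A$-modules. It is triangulated, with suspension $[1]$. The Nakayama functor $\nu$ is the degree shift $(1)$, so the Auslander--Reiten translation satisfies
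\begin{equation}\label{tau}
\tau X\cong X(1)[-2].
\end{equation}
The \emph{fibre} of $Y\to Z$ is the object $X$ in a triangle $X\to Y\to Z\to X[1]$.

Let $M_1,\dots,M_s$ be indecomposable objects of $\cT_\Lambda$, pairwise non-isomorphic up to degree shift. Let $\cM$ be the additive closure of all the $M_j(d)$. For an object $X=X_0$, define $X_{h+1}$ as the fibre of a minimal right $\cM$-approximation $M^h\to X_h$. We call $M_1,\dots,M_s$ an \emph{Auslander family} if, for every $X$, we have $X_h=0$ for large $h$. In that case we put
$$\ind X=\sum_h(-1)^h[M^h]\in\bigoplus_{j=1}^s\Z[q,q^{-1}]\,[M_j],\qquad\text{where }[M_j(d)]=q^d[M_j].$$

\begin{Lemma}\label{index}
Auslander families exist. For each of them, the $s\times s$ matrix with columns $\ind\tau M_j$ has determinant $q^{-n(\Lambda)}$.
\end{Lemma}

\begin{proof}
Represent the $M_j$ by indecomposable modules. Put $M=A\oplus M_1\oplus\dots\oplus M_s$ and $\Gamma=\End_A(M)^\op$, where we take homomorphisms of all degrees. Then $\Gamma$ is basic and graded, and $A\cong(1-e)\Gamma(1-e)$ for an idempotent $e$.

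Adding a projective cover to a right $\cM$-approximation of a graded module $X$ gives an approximation by degree shifts of summands of $M$. Its kernel is the fibre $X_1$, and $\Hom_A(M,X_1)$ is a syzygy of $\Hom_A(M,X)$. Moreover, every second syzygy of a graded $\Gamma$-module has the form $\Hom_A(M,X)$. Hence the $M_j$ form an Auslander family if and only if $\Gamma$ has finite global dimension. By Auslander's theorem \cite{Aus}, the endomorphism algebra of $\bigoplus_{i\ge1}A/{\rm rad}^iA$, with $i$ bounded by the Loewy length, has finite global dimension. These modules are graded, so Auslander families exist.

Fix one. The Grothendieck group of graded $\Gamma$-modules is free over $\Z[q,q^{-1}]$ on the classes of the projectives $\Hom_A(M,M')$, where $M'$ runs through the indecomposable summands of $M$. Modulo the classes for which $M'$ is projective, the class of $\Hom_A(M,X)$ is $\ind X$.

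Let $\Phi$ be the matrix expressing the classes of the injectives $D\Hom_A(M',M)$ in this basis. The multiplicities of the simple modules in the injectives are obtained from those in the projectives by transposing and replacing $q$ by $q^{-1}$. So $\det\Phi$ is the quotient of $\det C(q)$ and $\det C(q^{-1})$. By Theorem \ref{B}, $\det\Phi=1$.

If $Q$ is a projective $A$-module, then $D\Hom_A(Q,M)\cong\Hom_A(M,Q(1))$. A minimal projective presentation $Q_1\to Q_0\to M_j$ gives an exact sequence
$$0\to\Hom_A(M,\tau M_j)\to\Hom_A(M,\nu Q_1)\to\Hom_A(M,\nu Q_0)\to D\Hom_A(M_j,M)\to0.$$
Thus $\Phi$ is block triangular. One diagonal block is $q$ times the identity matrix of size $n(\Lambda)$, and the other has columns $\ind\tau M_j$.
\end{proof}

The idea of carrying an Auslander generator along a stable equivalence comes from \cite{Gu,Du}.

\begin{Cor}\label{rep}
Assume that $\Lambda$ has no simple block. If $\cT_\Lambda$ and $\cT_{\Lambda'}$ are equivalent as additive categories, then $n(\Lambda)=n(\Lambda')$.
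\end{Cor}

\begin{proof}
We check that the equivalence preserves all the data in Lemma \ref{index}. Let $Z$ be indecomposable and let $g:Y\to Z$ be non-zero, with fibre $X$. Then $X\to Y$ is a weak kernel of $g$. It is right minimal, since otherwise $Z[-1]\to X$ would be a split monomorphism and $g$ would vanish. So the fibre of $g$ is determined by the additive category.

The sink map of $Z$ in $\cT_\Lambda$ vanishes only if the almost split sequence ending at $Z$ has a projective middle term. That term then has length two, which happens only if $\Lambda$ has a simple block. So all sink maps are non-zero, in $\cT_\Lambda$ and hence in $\cT_{\Lambda'}$. In the almost split triangle
$$Z[-1]\to\tau Z\to Y\to Z,$$
the second map is therefore the minimal weak kernel of the sink map. The first map is non-zero with indecomposable source, so it is the minimal weak kernel of the second.

It follows that the equivalence commutes on objects with $\tau$ and $[-1]$, and by \eqref{tau} with the degree shift. It preserves the fibre of every map with indecomposable target, since the fibre of $0\to Z$ is $Z[-1]$. So it sends an Auslander family to an Auslander family and preserves $\ind$. Lemma \ref{index} gives $q^{-n(\Lambda)}=q^{-n(\Lambda')}$.
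\end{proof}

\begin{Remark}
Lemma \ref{index} can be checked by hand for $\Lambda=k$. Here $A=k[x]/(x^2)$, and $M_1=k$ is an Auslander family. Up to transposition, the graded Cartan matrix of $\Gamma$ is $\left(\begin{smallmatrix}1+q&1\\q&1\end{smallmatrix}\right)$, which has determinant $1$. We have $\tau k=k(-1)$, so $\ind\tau M_1=q^{-1}[M_1]$.
\end{Remark}

\subsection{Ext-projective and Ext-injective modules}

A subcategory is \emph{resolving} if it contains the projectives and is closed under extensions and kernels of epimorphisms. \emph{Coresolving} is the dual notion. Let $\cX$ be contravariantly finite and resolving, and put $\cY=\cX^\perp$. We use the following facts and their duals.
\begin{enumerate}[(R1)]
\item $(\cX,\cY)$ is a \emph{complete hereditary cotorsion pair}. That is, $\cX={}^\perp\cY$, and each module $M$ fits into exact sequences $0\to Y\to X\to M\to0$ and $0\to M\to Y'\to X'\to0$ with $X,X'\in\cX$ and $Y,Y'\in\cY$ \cite[Section 3]{AR}.
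\item Every module in $\cX$ is a summand of a module filtered by the minimal right $\cX$-approximations of the simple modules \cite[Section 3]{AR}.
\item $\cX$ is covariantly finite \cite{KS}.
\end{enumerate}
Since $\cX$ is closed under syzygies, a module $Y$ lies in $\cY$ as soon as $\Ext^1_\Lambda(\cX,Y)=0$. In particular, the Ext-injectives of $\cX$ are the modules in $\cX\cap\cY$.

A self-orthogonal module $T$ is \emph{Wakamatsu tilting} if there is an exact sequence $0\to\Lambda\to T^0\to T^1\to\cdots$ with $T^i\in\add T$ and all kernels in ${}^\perp T$. The next theorem is the version for repetitive algebras of Wakamatsu's theorem \cite{Wa} on trivial extensions.

\begin{Theo}[Wei \cite{Wei}]\label{wei}
Let $T$ be a Wakamatsu tilting $\Lambda$-module and let $\Lambda'=\End_\Lambda(T)^\op$. Let $(\cX,\cY)$ and $(\cG,\cK)$ be complete hereditary cotorsion pairs in $\mmod\Lambda$ and $\mmod\Lambda'$, with $\cX\cap\cY=\add T$ and $\cG\cap\cK=\add DT$. Assume that $\Hom_\Lambda(T,-)$ and $T\otimes_{\Lambda'}-$ restrict to inverse equivalences between $\cY$ and $\cG$. Assume also that $DT\otimes_\Lambda-$ and $\Hom_{\Lambda'}(DT,-)$ restrict to inverse equivalences between $\cX$ and $\cK$. Then $\cT_\Lambda$ and $\cT_{\Lambda'}$ are equivalent.
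\end{Theo}

Most of the following lemma is standard; compare \cite{AS,En1}.

\begin{Lemma}\label{embed}
Let $\cC\subseteq\mmod\Lambda$ be functorially finite and closed under extensions. Assume that its Ext-projectives form the category $\add Q$ for a basic module $Q$, and put $\Lambda_1=\End_\Lambda(Q)^\op$. Then $H=\Hom_\Lambda(Q,-)$ is fully faithful on $\cC$ and preserves $\Ext^1$. Its image is a contravariantly finite resolving subcategory of $\mmod\Lambda_1$.
\end{Lemma}

\begin{proof}
Let $X\in\cC$. The functor $\Ext^1_\Lambda(X,-)$ on $\cC$ is a quotient of $\Hom_\Lambda(\Omega X,-)$, so it is finitely generated by covariant finiteness. Choose a generator
$$\xi:\quad 0\to K\to Q_0\to X\to0$$
with $K\in\cC$ of least length. By Fitting's lemma, every endomorphism of $K$ fixing $\xi$ is invertible.

We claim that $Q_0$ is Ext-projective. Let $\eta:0\to Y\to Z\to Q_0\to0$ be exact with $Y\in\cC$. Let $K'\in\cC$ be the inverse image of $K$ in $Z$, with projection $\pi:K'\to K$. The extension $0\to K'\to Z\to X\to0$ is induced from $\xi$ by a map $\sigma:K\to K'$. Then $\pi\sigma$ fixes $\xi$, so $\pi$ splits. Hence $\eta$ lies in the image of $\Ext^1_\Lambda(X,Y)$. This image is zero because $\xi$ is a generator, which proves the claim.

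The functor $H$ is exact on short exact sequences in $\cC$ and is fully faithful on $\add Q$. Applying it to $\xi$ and to the corresponding sequence for $K$ shows that $H$ is fully faithful on $\cC$ and preserves $\Ext^1$. So the image contains the projectives and is closed under summands, extensions and syzygies. It is therefore resolving.

Finally, let $M\in\mmod\Lambda_1$. An injective copresentation of $M$ exhibits the functor $\Hom_{\Lambda_1}(H(-),M)$ on $\mmod\Lambda$ as the kernel of a morphism
$$D\Hom_\Lambda(Q^0,-)\to D\Hom_\Lambda(Q^1,-),\qquad Q^0,Q^1\in\add Q.$$
These two functors are finitely presented, hence so is the kernel. As $\cC$ is contravariantly finite, the restriction of the kernel to $\cC$ is finitely generated. A generator is a right $H(\cC)$-approximation of $M$.
\end{proof}

\begin{Theo}\label{res}
Let $\cX$ be a contravariantly finite resolving subcategory of $\mmod\Lambda$. Then $\cX\cap\cX^\perp=\add T$ for a Wakamatsu tilting module $T$ with $|T|=n(\Lambda)$.
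\end{Theo}

\begin{proof}
A simple block of $\Lambda$ contributes one to both numbers, so we may assume that there is none. Put $\cY=\cX^\perp$.

By (R1), every $X\in\cX$ embeds in a module of $\cX\cap\cY$ with cokernel in $\cX$. Choose such embeddings $X_i\to T_i$ for the finitely many modules in (R2). By the horseshoe lemma, every module filtered by the $X_i$ embeds in a sum of copies of the $T_i$ with cokernel in $\cX$. So does every summand of such a module, and for an Ext-injective module the embedding splits. Hence $\cX\cap\cY=\add T$ for a basic module $T$. Iterating the embeddings, starting from $\Lambda$, shows that $T$ is Wakamatsu tilting.

Put $\Lambda'=\End_\Lambda(T)^\op$. We verify the hypotheses of Theorem \ref{wei}. By (R3) and the dual of Lemma \ref{embed}, the functor
$$H'=D\Hom_\Lambda(-,T)\cong DT\otimes_\Lambda-$$
identifies $\cX$ with a covariantly finite coresolving subcategory $\cK$ of $\mmod\Lambda'$, and it preserves $\Ext^1$. Its inverse is $\Hom_{\Lambda'}(DT,-)$, since $H'\Lambda=DT$. With $\cG={}^\perp\cK$ we get a complete hereditary cotorsion pair $(\cG,\cK)$. The category $\cG\cap\cK$ consists of the Ext-projectives of $\cK$, so it is $\add DT$.

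By (R1), every $Y\in\cY$ has a resolution $T_\bullet$ by modules in $\add T$ with all kernels in $\cY$. This resolution stays exact under $\Hom_\Lambda(X,-)$ for $X\in\cX$. In particular, $T\otimes_{\Lambda'}\Hom_\Lambda(T,Y)\to Y$ is an isomorphism. It remains to show that $\cG=\Hom_\Lambda(T,\cY)$.

Any $\Lambda'$-module $M$ has a projective resolution $\Hom_\Lambda(T,T_\bullet)$, where $T_\bullet$ is a complex in $\add T$. For $X\in\cX$ we then have
$$\Ext^j_{\Lambda'}(M,H'X)\cong DH_j\big(\Hom_\Lambda(X,T_\bullet)\big).$$
For $M=\Hom_\Lambda(T,Y)$ we may use the resolution of $Y$ above, and we find $M\in\cG$.

Conversely, let $M\in\cG$. Then $\Hom_\Lambda(X,T_\bullet)$ is exact in positive degrees for all $X\in\cX$. Taking $X=\Lambda$ shows that $T_\bullet$ resolves a module $Y$. Let $Z_j$ be the kernel of $T_j\to T_{j-1}$. The map $\Hom_\Lambda(X,T_2)\to\Hom_\Lambda(X,Z_1)$ is surjective, so $\Ext^1_\Lambda(X,Z_2)=0$ for all $X\in\cX$. Thus $Z_2\in\cY$. Since $\cY$ is coresolving, it also contains $Z_1$, the image of $T_1\to T_0$, and $Y$. Hence $M\cong\Hom_\Lambda(T,Y)$ with $Y\in\cY$.

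Theorem \ref{wei} and Corollary \ref{rep} now give $|T|=n(\Lambda')=n(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By duality, we may assume that the Ext-projectives of $\cC$ form $\add Q$ with $Q$ basic. Lemma \ref{embed} identifies $\cC$, together with $\Ext^1$, with a contravariantly finite resolving subcategory over an algebra having $|Q|$ simple modules. By Theorem \ref{res}, there are exactly $|Q|$ indecomposable Ext-injectives.
\end{proof}

\section{Applications}

\subsection{Self-orthogonal modules}

We begin with a completion theorem in the style of Bongartz's lemma. It needs no assumption on projective or injective dimension, and it contains Proposition \ref{C}.

\begin{Prop}\label{bong}
Let $M$ be self-orthogonal with ${}^\perp M$ contravariantly finite. Then $M\in\add T$ for a Wakamatsu tilting module $T$ with $|T|=n(\Lambda)$.
\end{Prop}

\begin{proof}
The category ${}^\perp M$ is resolving, and $M$ is Ext-injective in it. Apply Theorem \ref{res}.
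\end{proof}

The Auslander--Reiten conjecture predicted that $M$ is projective whenever $\Lambda\oplus M$ is self-orthogonal. It remains true in the following form.

\begin{Cor}\label{arc}
If $\Lambda\oplus M$ is self-orthogonal and ${}^\perp(\Lambda\oplus M)$ is contravariantly finite, then $M$ is projective.
\end{Cor}

\begin{proof}
Proposition \ref{bong} gives $|\Lambda\oplus M|\le n(\Lambda)=|\Lambda|$.
\end{proof}

\subsection{Nunke's condition}

Nunke's condition says that a module $X$ with $\Ext^i_\Lambda(X,\Lambda)=0$ for all $i\ge0$ is zero. The generalized Nakayama conjecture is the case where $X$ is simple.

\begin{proof}[Proof of Proposition \ref{Dd}]
The $n(\Lambda)$ indecomposable projective modules are Ext-injective in ${}^\perp\Lambda$. By Theorem \ref{res}, there are no other indecomposable Ext-injectives. So, by (R1), every $X\in{}^\perp\Lambda$ embeds in a projective module with cokernel in ${}^\perp\Lambda$. Iterating, and splicing with a projective resolution of $X$, gives a totally acyclic complex of projectives. Thus $X$ is Gorenstein projective. If also $\Hom_\Lambda(X,\Lambda)=0$, then the embedding shows that $X=0$.
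\end{proof}

The recent counterexamples show that the finiteness hypothesis in our results is needed.

\begin{Exam}\label{sharp}
By \cite{O2}, there is an algebra $\Lambda$ over an algebraically closed field of characteristic two with a non-projective module $Z$ such that $\Lambda\oplus Z$ is self-orthogonal. The category $\cC={}^\perp(\Lambda\oplus Z)$ is resolving, so it has exactly $n(\Lambda)$ indecomposable Ext-projective modules. Every summand of $\Lambda\oplus Z$ is Ext-injective in $\cC$, which gives at least $n(\Lambda)+1$ indecomposable Ext-injectives. Hence Theorem \ref{A} fails without functorial finiteness. By Corollary \ref{arc}, the category ${}^\perp(\Lambda\oplus Z)$ is not contravariantly finite for any counterexample to the Auslander--Reiten conjecture over an algebraically closed field.
\end{Exam}

\end{document}
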